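\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\Per}{\mathcal P}
\newcommand{\Kb}{\overline K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Ve}{\mathsf V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Complete subvarieties meeting the ordinary locus]{Complete subvarieties of the Siegel moduli space that meet the ordinary locus}
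\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every characteristic $p>0$ the maximal dimension of a complete, generically ordinary subvariety of $\Ag$ with big monodromy is $g-1$. We deduce that every complete subvariety meeting the ordinary locus has codimension at least $g^2/4$.
\end{abstract}

\maketitle

\section{Introduction}

In his 1999 paper \cite{vdG}, van der Geer showed that the top Chern class $\lambda_g$ of the Hodge bundle vanishes rationally on the moduli space $\Ag$ of principally polarized abelian varieties. He deduced that a complete subvariety has codimension at least $g$, in any characteristic. Over $\C$, Keel and Sadun \cite{KS} proved Oort's conjecture that the inequality is strict for $g\ge3$. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} then determined the maximal dimension over $\C$. Their central result is the following.

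\begin{thm}[{\cite[Theorem A]{GMST}}]\label{11}
The maximal dimension of a Hodge generic compact subvariety of $\Ag\otimes\C$ is $g-1$.
\end{thm}

It is natural to ask what remains of this in characteristic $p$. Let $k=\overline{\F}_p$, and let $\Ag$ from now on be the moduli space over $k$, with a symplectic level structure of level at least $3$ and prime to $p$. Subvarieties are irreducible. Fix a prime $\ell\ne p$. We say that $Y\subset\Ag$ has \emph{big monodromy} if the $\ell$-adic monodromy group of its smooth locus is Zariski dense in $\Sp_{2g}$. Over $\C$, and in positive dimension, this is the same as being Hodge generic.

The literal analogue of Theorem~\ref{11} is false. For $g\ge3$ the $p$-rank zero locus is complete of dimension $g(g-1)/2$, and it has big monodromy \cite{Chai05}. The problem therefore concerns subvarieties that meet the ordinary locus. For these we know of no published bound better than van der Geer's. In this paper we settle the problem: the answer is again $g-1$, for all $p$. See Theorems~\ref{21} and~\ref{22} for the precise statements.

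The complex proofs do not carry over. Keel and Sadun use the semi-positivity of the Hodge metric, which turns the relation $\lambda_g=0$ into a condition on each tangent space. The proof of Theorem~\ref{11} uses the Ax--Schanuel theorem and the density of Hecke translates in the analytic topology. In characteristic $p$ the Hodge bundle is not nef. One has the Serre--Tate coordinates, but they are defined only at ordinary points and give no direct control of intersection numbers.

To get around these difficulties we use another symmetric matrix of periods. Its entries are Witt vectors which measure the failure of the unit root subcrystal to extend across the non-ordinary locus. Each entry has a polar divisor, and this is a nef class on the tower of all finite covers of $Y$. Using $\lambda_g=0$ along a chain of inseparable isogenies, we show that the $g$ entries of any row have intersection product zero. This replaces the pointwise condition of Keel and Sadun.

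The second ingredient replaces Ax--Schanuel, as it is used in \cite{ACZ,GMST}. We show that a degenerate row becomes less degenerate when we add to it $p^j$ times a second row. The reason is that multiplication by $p^j$ twists leading terms by a power of Frobenius. A linear relation which survives all these twists is defined over $\F_p$, and the Hodge index theorem shows that big monodromy excludes such a relation.

Several ideas come from elsewhere. The growth of the unit root subcrystal was studied by Dwork and Sperber \cite{DS} and by Kramer-Miller \cite{KM}, and the slope filtration in reverse order by de Jong \cite{dJ98}. Perturbation by a high power of $p$ is the device behind Chai's rigidity theorem \cite{Chai08}. Our limits of divisors are a variant of the adelic divisors of Yuan and Zhang \cite{YZ}.

Section~2 states the main theorems and the three results on which they rest, and deduces Theorem~\ref{21} from those. The three results are proved in Sections~3, 4 and~5. Section~5 makes no use of abelian varieties. In Section~6 we remove the assumption on the monodromy.

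\section{Statements and methods}

\subsection{}
Our main results are as follows.

\begin{thm}\label{21}
Let $g\ge2$. A complete subvariety of $\Ag$ which meets the ordinary locus and has big monodromy has dimension at most $g-1$. This bound is attained.
\end{thm}

\begin{thm}\label{22}
A complete subvariety of $\Ag$ which meets the ordinary locus has dimension at most $g(g+2)/4$. Equivalently, its codimension is at least $g^2/4$.
\end{thm}

\subsection{}
Let $Y$ be a projective variety over $k$ of dimension $d$, with function field $K$ and a very ample class $H$. We regard divisors as functions on the set of real valuations $v$ of $\Kb$ that are trivial on $k$. For $y\in\Kb$ we write $|y|$ for the function $v\mapsto -v(y)$. Thus $|\cdot|$ is a \emph{logarithmic} absolute value, and $|0|=-\infty$. For a function $F$ we put $F^+=\max(F,0)$, and we call $\{F\ne0\}$ its support.

A \emph{model} is a normal projective variety $Y'\to Y$ whose function field is a finite extension of $K$ in $\Kb$. A $\Q$-Cartier divisor on a model defines a function, whose value at $v$ is the valuation of a local equation at the centre of $v$. We call this function a \emph{model divisor}. It is non-negative exactly when the divisor is effective. The maximum of two model divisors is a model divisor, obtained by blowing up a sum of two fractional ideals, and it is nef if both are. In particular the polar divisor $|y|^+$ is nef. Intersection numbers on $Y'$ are divided by $[k(Y'):K]$.

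An \emph{error term} is a sequence $R_n=\kappa_nB$, where $B\ge0$ is a nef model divisor and the $\kappa_n$ are rational numbers decreasing to $0$. A function $L$ is \emph{nef} if $-R_n\le L-L_n\le R_n$ for some nef model divisors $L_n$ and some error term. A \emph{divisor} is a difference of two nef functions. Nef divisors are stable under sums, maxima and positive real multiples, so divisors form a real vector space stable under $\max$ and $\min$. Intersection numbers extend to divisors by continuity, as in \cite{YZ}. For a product $\Pi$ of $r\le d$ nef divisors, we write $\Pi\equiv0$ if $\Pi\cdot H^{d-r}=0$. Since $H$ is big on every model, the product of $\Pi$ with any $d-r$ nef divisors is then zero.

We use three standard facts.
\begin{itemize}
\item[(D1)] The product of a divisor $F\ge0$ with $d-1$ nef divisors is non-negative.
\item[(D2)] A product is zero if two of its factors have disjoint supports. So in a product with a factor $G$, the other factors may be changed outside the support of $G$.
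\item[(D3)] (Hodge index.) Let $\Omega\not\equiv0$ be a product of $d-2$ nef divisors. The form $q(F,F')=F\cdot F'\cdot\Omega$ is positive on $H$ and negative semi-definite on $H^\perp$.
\end{itemize}
For (D2), note that effective Cartier divisors $F,F'$ on a model with $\min(F,F')=0$ do not meet. The general case follows on approximating $F^+$ by $(F_n-R_n)^+$. From (D3) we get two consequences. If $q$ vanishes on the span of $E$ and $E'$, then $q(E,\cdot)$ and $q(E',\cdot)$ are linearly dependent. If $q(L,L)>0$, $q(L,E)=0$ and $q(E,E)\ge0$, then $q(E,\cdot)=0$.

\begin{lemma}\label{23}
Let $2\le r\le d$, and let $L,M\ge0$ be nef, with $M^{r-1}\not\equiv0$.

{\rm (1)} If $L\not\equiv0$, then $L\cdot M^{r-2}\not\equiv0$.

{\rm (2)} Suppose that $M^r\equiv0$, that $L^{r-1}\not\equiv0$, and that $L$ is bounded by a multiple of $M$. Then the linear forms $F\mapsto F\cdot L^{r-1}\cdot H^{d-r}$ and $F\mapsto F\cdot M^{r-1}\cdot H^{d-r}$ are positive multiples of each other.
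\end{lemma}

\begin{proof}
For (1), suppose that $L\cdot M^i\not\equiv0$ and $L\cdot M^{i+1}\equiv0$ with $i\le r-3$. The second consequence of (D3), with $\Omega=M^iH^{d-2-i}$, gives a contradiction. For (2), apply the first consequence with $\Omega=L^iM^{r-2-i}H^{d-r}$ for $0\le i\le r-2$.
\end{proof}

\subsection{}
Let $W=W(\Kb)$, with Frobenius $\varphi$. For $x=\sum p^i[x_i]\in W$ put
\[ |x|_n=\max_{i\le n}|x_i|^+ . \]
Call $x$ \emph{moderate} if there is a model divisor $B$ with $|x|_n\le(n+1)B$ for all $n$. The moderate elements form a $\varphi$-stable subring $W^{\rm m}$. The $\Q_p$-vector space of \emph{periods} is
\[ \Per=\{X\in W[1/p]/W^{\rm m}[1/p]\;;\;X=p\,\varphi(X)\}. \]

\begin{lemma}\label{24}
Let $X\in\Per$ be represented by $\sum p^i[x_i]$. The limit
\[ \eps(X)=\lim_n p^{-n}|x_n|^+ \]
exists, depends only on $X$, and is nef. One has $\eps(pX)=\eps(X)/p$, and $\eps(cX+c'X')\le\max(\eps(X),\eps(X'))$ for $c,c'\in\Z_p$.

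Call a sequence $(y_n)$ in $\Kb$ an \emph{approximation} of $X$ if $|y_n-x_n^{1/p^n}|\le\max(\eps(X)/p,R_n)$ for some error term. Let $j\ge0$, and let $(y_n)$, $(y'_n)$, $(w_n)$ be approximations of $X$, $X'$, $X+p^jX'$. Then there is an error term such that
\begin{align}
\max(|y_n|,R_n)&=\max(\eps(X),R_n),\label{eq:a}\\
|y_{n'}-y_n|&\le\max(\eps(X)/p,\,R_n)\qquad(n'\ge n),\label{eq:b}\\
|w_n-y_n-(y'_n)^{1/p^j}|&\le\max(\eps(X)/p,\ \eps(X')/p^{j+1},\ R_n).\label{eq:c}
\end{align}
\end{lemma}

Now let $Y\subset\Ag$ be complete and generically ordinary, with geometric generic fibre $A$. Let $\lambda$ be the first Chern class of the Hodge bundle; it is ample on $Y$. Put $V=\Hom(\mu_{p^\infty},A[p^\infty])\otimes\Q_p$, and fix a basis $f_1,\dots,f_g$ of the lattice $\Hom(\mu_{p^\infty},A[p^\infty])$.

\begin{prop}\label{25}
There is a natural $\Aut(\Kb/K)$-equivariant linear map $X:\Sym^2V\to\Per$. Write $\eps(\tau)=\eps(X(\tau))$. There is an effective model divisor $h$ of class $\lambda$ such that $h\le g\max_{i,j}\eps(f_if_j)$.
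\end{prop}

For $a\in V$ put $M_a=\sum_i\eps(af_i)$. This is the divisor attached to the row $a$ of the period matrix.

\begin{thm}\label{26}
If $d\ge g$, then $M_a^g\equiv0$ for every $a\in V$.
\end{thm}

The next theorem holds for any projective variety $Y$. For a linear map $Z:U\to\Per$, put $M(Z)=\sum_i\eps(Zb_i)$, where $(b_i)$ is a fixed basis of $U$. Another basis gives a divisor lying between two positive multiples of $M(Z)$.

\begin{thm}\label{27}
Let $U$ be a $\Q_p$-vector space of dimension $r$, with $2\le r\le d$. Let $0\ne a\in U$, and let $Z,Z':U\to\Per$ be linear maps. Put $\Gamma(F)=F\cdot M(Z)^{r-1}\cdot H^{d-r}$. Assume that
\begin{itemize}
\item[(i)] $M(Z)^r\equiv0$ and $\eps(Za)\cdot M(Z)^{r-2}\not\equiv0$;
\item[(ii)] $\Gamma(\eps(Z'b))=0$ if and only if $b\in\Q_pa$.
\end{itemize}
Then $M(Z+p^jZ')^r\not\equiv0$ for infinitely many $j\ge0$.
\end{thm}

\subsection{}\label{mono}
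We recall the known results on monodromy that we need. Let $Y^\circ$ be the smooth ordinary locus of $Y$. Let $G$ be the identity component of the Zariski closure of its $\ell$-adic monodromy; it is semisimple.
\begin{itemize}
\item[(M1)] Over algebraically closed coefficient fields, $G$ with its $2g$-dimensional representation agrees with the identity component of the monodromy group of the overconvergent isocrystal of $A$ on $Y^\circ$ \cite{DA20}.
\item[(M2)] The monodromy group of the convergent isocrystal is the stabilizer of the unit root subspace in the overconvergent monodromy group. It is parabolic, and it acts semisimply on the two graded pieces \cite{DA23}. Its image on the unit root subspace is, up to components, the Zariski closure of the monodromy on $V$ \cite{Crew}.
\item[(M3)] The formal completion of $Y^\circ$ at a closed point lies in a subtorus of the Serre--Tate torus whose dimension is at most that of the unipotent radical of this parabolic group \cite{Chai03,vH}.
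\end{itemize}
If $Y$ has big monodromy, then by (M1) and (M2) the Zariski closure of the image of $\Aut(\Kb/K)$ in $\GL(V)$ contains $\SL(V)$. The image therefore contains an open subgroup of $\SL(V)$.

\subsection{}{\bf Proof of Theorem~\ref{21}.}
Suppose that $d\ge g$. Intersection numbers are invariant under $\Aut(\Kb/K)$. So $\{\tau\,;\,\eps(\tau)\equiv0\}$ is an invariant subspace of $\Sym^2V$. It is proper by Proposition~\ref{25}, and hence zero.

Let $r$ be the least integer such that $M_a^r\equiv0$ for all $a\in V$. Then $2\le r\le g$ by Theorem~\ref{26}. Choose $a$ with $M_a^{r-1}\not\equiv0$, and put $\Gamma_a(F)=F\cdot M_a^{r-1}\cdot H^{d-r}$. The subspace
\[ \mathcal N=\{\tau\in\Sym^2V\;;\;\Gamma_a(\eps(\tau))=0\} \]
contains $aV$. It is proper, since $\Gamma_a(h)>0$. By Lemma~\ref{23}~(2) it is invariant under the stabilizer of $a$ in the monodromy group. This stabilizer acts irreducibly on $\Sym^2V/aV=\Sym^2(V/\Q_pa)$. Hence $\mathcal N=aV$.

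By Lemma~\ref{23}~(1), $\eps(a^2)\cdot M_a^{r-2}\not\equiv0$. Expanding this product, we find $r-2$ of the $f_i$ such that the product of $\eps(a^2)$ with the corresponding $\eps(af_i)$ is not $\equiv0$. Let $U\subset V$ be an $r$-dimensional subspace containing $a$ and these $f_i$. Choose $a'\notin\Q_pa$, and put $Zb=X(ab)$ and $Z'b=X(a'b)$. Condition (i) of Theorem~\ref{27} holds. Condition (ii) holds because $\Gamma$ is a positive multiple of $\Gamma_a$ and $\mathcal N=aV$. So $M_{a+p^ja'}^r\not\equiv0$ for some $j$. This contradicts the definition of $r$.

It remains to see that the bound is attained. The boundary of the minimal compactification of $\Ag$ has codimension $g$ \cite{FC}. So a general linear section of dimension $g-1$ avoids the boundary, and it meets the ordinary locus. The $\ell$-adic monodromy group of $\Ag$ is open in $\Sp_{2g}(\Z_\ell)$, and its Frattini quotient is finite. By Bertini's theorem \cite{Jou}, the corresponding finite cover remains irreducible over a general linear section. Such a section has the same monodromy group as $\Ag$. \qed

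\section{Proof of Lemma~\ref{24} and Proposition~\ref{25}}

\subsection{}{\bf Proof of Lemma~\ref{24}.}
Let $O_v$ be the valuation ring of $v$. The number $|x|_n(v)$ is the least value $v(t)\ge0$ for which $[t]x\in W(O_v)+p^{n+1}W$. Hence
\begin{gather*}
|x+x'|_n\le\max(|x|_n,|x'|_n),\qquad |xx'|_n\le\max_{i+j=n}(|x|_i+|x'|_j),\\
|\varphi x|_n=p|x|_n,\qquad |px|_{n+1}=|x|_n .
\end{gather*}
Moreover, the Teichm\"uller coefficients of a sum satisfy
\begin{equation}\label{eq:carry}
|(x+x')_n-x_n-x'_n|\le\max(|x|_{n-1},|x'|_{n-1}).
\end{equation}
These rules show that $W^{\rm m}$ is a ring and that $W\cap W^{\rm m}[1/p]=W^{\rm m}$. By a geometric series, a moderate unit of $W$ has a moderate inverse.

After scaling we may represent $X$ by $x\in W$. Put $c=x-p\varphi x$, and choose $B$ with $|c|_n\le(n+1)B$. Put $e_n=p^{-n}|x|_n$ and $B_n=(n+2)p^{-n-1}B$; the $B_n$ decrease. From $x=p\varphi x+c$ we get $\max(e_{n+1},B_n)=\max(e_n,B_n)$. So $\eps=\lim e_n$ exists, and
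\begin{equation}\label{eq:en}
\max(\eps,B_n)=\max(e_n,B_n).
\end{equation}
Since $e_0=|c|_0\le B$ and $B_0\le B$, we also obtain
\begin{equation}\label{eq:bound}
\eps(v)\le B(v).
\end{equation}
This last inequality uses only the bounds $|c|_n(v)\le(n+1)B(v)$ at the one valuation $v$.

Where $\eps>B_{n-1}$, we have $e_{n-1}=e_n=\eps$. Then $|x|_n>|x|_{n-1}$, and so $p^{-n}|x_n|=\eps$. Elsewhere $p^{-n}|x_n|\le B_{n-1}$. This proves \eqref{eq:a}. It also shows that $\eps=\eps(X)$ is a limit of the polar divisors $|x_n^{1/p^n}|^+$, and is therefore nef. The formula $\eps=\lim e_n$ gives the other stated properties of $\eps$.

Applying \eqref{eq:carry} to $p\varphi x+c$ gives $|x_{n+1}-x_n^p|\le\max(p|x|_{n-1},(n+2)B)$. Taking $p^{n+1}$-th roots and using \eqref{eq:en}, we get \eqref{eq:b}. By \eqref{eq:carry} again, the notion of approximation does not depend on the representative, and \eqref{eq:c} holds for $j=0$. The general case follows from \eqref{eq:b} and $(p^jx')_n=x'_{n-j}$. \qed

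\subsection{}
In this subsection and the next, $A$ is any ordinary abelian variety of dimension $g$ over $\Kb$ which extends to an abelian scheme over some model. We do not fix a polarization.

Put $D(A)=H^1_{\rm cris}(A^\vee/W)$, with its operators $\Fr$ and $\Ve$. Put $T_0(A)=D(A)^{\Fr=1}$ and $T_1(A)=D(A)^{\Ve=1}$. These are free $\Z_p$-modules of rank $g$, and
\[ T_0(A)=\Hom(\mu_{p^\infty},A[p^\infty]),\qquad D(A)=(T_0(A)\oplus T_1(A))\otimes W . \]
There is a perfect pairing of $D(A)$ with $D(A^\vee)$ such that $\langle\Fr x,\Fr x'\rangle=p\varphi\langle x,x'\rangle$. Under it, $T_i(A)$ is orthogonal to $T_i(A^\vee)$ and dual to $T_{1-i}(A^\vee)$.

For each $v$, the abelian scheme over $O_v$ gives a free $W(O_v)$-lattice $D_v(A)\subset D(A)$. It is stable under $\Fr$ and $\Ve$, and compatible with duality and isogenies \cite{BBM}. We define $|x|_n(v)$ for $x\in D(A)$ by taking the maximum over the coordinates in a basis of $D_v(A)$. Moderate vectors are defined as before. We have $|\Fr x|_n\le p|x|_n$ and $|\Ve x|_n\le|x|_n/p$. The second inequality shows that $T_1(A)\subset D_v(A)$ for all $v$.

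The module $D(A)$ has a moderate basis. To see this, let $Y'$ be a model over which $A$ extends, and let $\mathcal H=H^1_{\rm dR}(A^\vee/Y')$. For a sufficiently ample $\mathcal L$, the bundle $\mathcal H\otimes\mathcal L$ is globally generated and has a left resolution whose first $d+1$ terms are sums of ample line bundles. So its high Frobenius pull-backs have no $H^1$. In other words, its $H^1$ on the perfection of $Y'$ vanishes. Twist the Dieudonn\'e module on the perfection by the Teichm\"uller lift of $\mathcal L$. Then global sections lift from modulo $p$ to modulo every $p^n$. Trivializing $\mathcal L$ generically, we get a basis of $D(A)$ on which $|\cdot|_n$ is bounded by one model divisor for all $n$.

It follows, by inverting a moderate $g\times g$ matrix, that for every $f\in T_0(A)$ there is a moderate vector $f^\dagger$ having the same pairings with $T_1(A^\vee)$ as $f$. Equivalently, $f^\dagger\equiv f$ modulo $T_1(A)\otimes W$. For $f'\in T_0(A^\vee)$ put
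\[ X(f,f')=\langle f^\dagger,f'\rangle \bmod W^{\rm m}. \]
If $x\in T_1(A)\otimes W$ is moderate, then $\langle x,f'\rangle=\langle x,f'^\dagger\rangle$ is moderate. So $X(f,f')$ does not depend on the choice of $f^\dagger$. It is a period, because
\begin{equation}\label{eq:cocycle}
\langle f^\dagger,f'\rangle-p\varphi\langle f^\dagger,f'\rangle=\langle f^\dagger-\Fr f^\dagger,f'\rangle=\langle f^\dagger-\Fr f^\dagger,f'^\dagger\rangle .
\end{equation}
The pairing $X$ is bilinear and compatible with $\Aut(\Kb/K)$. For an isogeny $\pi$ one has $X(\pi f,f')=X(f,\pi^\vee f')$.

\subsection{}
A basis $u'_1,\dots,u'_g$ of $T_1(A^\vee)$ reduces modulo $p$ to a basis of the Hodge subspace $\omega_A\subset H^1_{\rm dR}(A)$. Their exterior product is a regular section of $\det\omega_A$ on some model. Let $h_A\ge0$ be its divisor.

\begin{lemma}\label{31}
Let $(f_i)$ and $(f'_j)$ be bases of $T_0(A)$ and $T_0(A^\vee)$. Then
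\[ h_A/g\ \le\ \max_{i,j}\eps(X(f_i,f'_j))\ \le\ p\,(h_A+h_{A^\vee}). \]
\end{lemma}

\begin{proof}
Let $f\in T_0(A)$. From $pf=\Ve f$ we get $|f|_n=|pf|_{n+1}\le|f|_{n+1}/p$, and so $|f|_0\le p^{-n}|f|_n$. Let $(u_j)$ be the basis of $T_1(A)$ dual to $(f'_j)$. Then $f=f^\dagger-\sum_j\langle f^\dagger,f'_j\rangle u_j$. Letting $n\to\infty$ gives $|f|_0\le\max_j\eps(X(f,f'_j))$. As $\det\langle f_i,u'_j\rangle$ is a unit of $\Z_p$, we have $h_A\le\sum_i|f_i|_0$. This proves the first inequality.

For the second, fix $v$. By the argument which showed that $X$ is well defined, we may compute $\eps(X(f,f'))(v)$ from any $f^\dagger$ and $f'^\dagger$ for which $|\cdot|_n(v)$ grows at most linearly. Choose $x_1,\dots,x_g$ from a basis of $D_v(A)$ so that $\det\langle x_i,u'_j\rangle$ modulo $p$ has valuation $h_A(v)$. The inverse of this determinant satisfies $|\cdot|_n\le(n+1)h_A$ at $v$. So we may take $f^\dagger$ in the span of the $x_i$, with $|f^\dagger|_n\le(n+1)h_A$ at $v$. Likewise we may take $|f'^\dagger|_n\le(n+1)h_{A^\vee}$ at $v$. The element \eqref{eq:cocycle} then satisfies $|\cdot|_n\le(n+1)p(h_A+h_{A^\vee})$ at $v$. We conclude by \eqref{eq:bound}.
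\end{proof}

\subsection{}{\bf Proof of Proposition~\ref{25}.}
The principal polarization identifies $A^\vee$ with $A$ and makes the pairing alternating. For $f,f'\in T_0(A)$ we have $\langle f,f'\rangle=0$ and $\langle f-f^\dagger,f'-f'^\dagger\rangle=0$. Therefore
\[ \langle f^\dagger,f'\rangle-\langle f'^\dagger,f\rangle=\langle f^\dagger,f'^\dagger\rangle\in W^{\rm m}. \]
So $X$ is symmetric and defines a linear map on $\Sym^2V$. By Lemma~\ref{31} we may take $h=h_A$. \qed

\section{Proof of Theorem~\ref{26}}

\subsection{}
We may assume that $a$ is a primitive vector of $T_0(A)$. Put $A_j=A/a(\mu_{p^j})$. By flattening and alteration \cite{dJ96}, the chain $A_0\to\dots\to A_j$ extends to a chain of isogenies of abelian schemes over a smooth model. Let $C_i$ be the kernel of $A_i\to A_{i+1}$. It has order $p$ and is generically $\mu_p$, so it is killed by Frobenius. Hence $\mathcal L_i=\omega_{C_i}$ is a line bundle, and it is a quotient of $\omega_{A_i}$. Put $x_i=c_1(\mathcal L_i)$.

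By the Oort--Tate description \cite{OT}, the co-Lie complexes of $C_i$ and of its Cartier dual are $[\mathcal L_i^p\to\mathcal L_i]$ and $[\mathcal L_i^{-p}\to\mathcal L_i^{-1}]$. So in $K$-theory
\[ \omega_{A_{i+1}}=\omega_{A_i}+\mathcal L_i^p-\mathcal L_i,\qquad \omega_{A_{i+1}^\vee}=\omega_{A_i^\vee}+\mathcal L_i^{-1}-\mathcal L_i^{-p}. \]
Thus $\omega_{A_j}$ and $\omega_{A_j^\vee}$ have the same first Chern class $l_j$, and
\begin{equation}\label{eq:chern}
l_{j+1}=l_j+(p-1)x_j,\qquad c(\omega_{A_j^\vee})=c(\omega_A)\prod_{i<j}\frac{1-x_i}{1-px_i}.
\end{equation}
The class $l_j$ is nef \cite[Ch.~IX]{MB}.

We have $p^{-j}a\in T_0(A_j)$ and $T_0(A_j^\vee)=T_0(A^\vee)$. So Lemma~\ref{31}, applied to $A_j$, gives $p^j\eps(af_i)\le p(h_{A_j}+h_{A_j^\vee})$. Put $\hat l_j=p^{-j}l_j$. By (D1),
\[ M_a^g\cdot H^{d-g}\le(2pg)^g\;\hat l_j^{\,g}\cdot H^{d-g}. \]
It suffices to show that the right side tends to $0$.

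\subsection{}
Verschiebung maps the kernel of $\omega_{A_j}\to\mathcal L_j$ to its Frobenius twist, and does so bijectively at the generic point. Taking determinants, we see that $(p-1)(l_j-x_j)=pl_j-l_{j+1}$ is effective. So the numbers $\hat l_{j_1}\cdots\hat l_{j_g}\cdot H^{d-g}$ are non-negative and non-increasing in each index. They have a common limit $\Lambda$ when all the indices tend to infinity. Put
\[ \hat x_j=p^{-j}x_j=(p\hat l_{j+1}-\hat l_j)/(p-1). \]
Then $\hat x_{j_1}\cdots\hat x_{j_g}\cdot H^{d-g}$ also tends to $\Lambda$. Moreover, all products of the $\hat x_j$ with $H$ and with Chern classes of $\omega_A$ are bounded.

By \eqref{eq:chern}, $p^{-jg}c_g(\omega_{A_j^\vee})$ is the part of degree $g$ of
\[ \Big(\sum_s p^{-js}c_s(\omega_A)\Big)\prod_{i=1}^j\frac{1-p^{-i}\hat x_{j-i}}{1-p^{1-i}\hat x_{j-i}} . \]
The coefficients of the monomials of degree at most $g$ in this product are absolutely summable, uniformly in $j$. Also $\prod_{i\ge1}(1-p^{-i}t)/(1-p^{1-i}t)=1/(1-t)$. By dominated convergence,
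\[ \lim_{j\to\infty}p^{-jg}c_g(\omega_{A_j^\vee})\cdot H^{d-g}=\Lambda . \]

On the other hand, $c_g(\omega_{A_j^\vee})=0$ rationally. This is van der Geer's argument \cite{vdG}, which needs no principal polarization. For the structure map $\pi$ of $A_j$, the relative tangent bundle comes from the base, so Grothendieck--Riemann--Roch gives ${\rm ch}(R\pi_*\mathcal O)=0$. Since $R^i\pi_*\mathcal O=\bigwedge^i\omega_{A_j^\vee}^\vee$, the term of degree $g$ is $c_g(\omega_{A_j^\vee})$. Hence $\Lambda=0$. \qed

\section{Proof of Theorem~\ref{27}}

We assume throughout this section that $M(Z+p^jZ')^r\equiv0$ for all large $j$, and we derive a contradiction.

\subsection{}
Let $N=(N_1,\dots,N_r)$ be a vector of positive real weights for the variables $\xi_1,\dots,\xi_r$. For $y\in\Kb^r$ and an $N$-homogeneous polynomial $P\in k[\xi]$, put
\[ m_N(y)=\max_i|y_i|^+/N_i,\qquad \df P=(\deg P)\,m_N(y)-|P(y)|\ \ge0 . \]
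The next lemma says that the leading terms of a degenerate row satisfy a fixed equation.

\begin{lemma}\label{51}
Let $X_1,\dots,X_r$ be periods with $(\sum\eps(X_i))^r\equiv0$. Let $y_n\in\Kb^r$ be approximations of them, with error term $\kappa_nB$. Let $N\in(1,\infty)^r$, and let $\kappa>0$ be rational. Then there are a non-zero $N$-homogeneous polynomial $P_0$ and a number $\eta_0\in(0,1/4]$ with the following property. For all large $n$, and all $N'$ near $N$ for which $P_0$ is homogeneous, one has
\[ \df P_0\ge\eta_0\,m_{N'}(y_n)\quad\text{wherever}\quad m_{N'}(y_n)\ge\kappa B . \]
Here $\df$ is computed from $N'$ and $y_n$.
\end{lemma}

\begin{proof}
Fix $n_0$ with $\kappa_{n_0}\le\kappa/4$, and write $y=(y_1,\dots,y_r)$ for the term of index $n_0$. We may assume that no $y_i$ is zero, since adding a constant does not affect the estimates. Put $G=(\min_i|y_i|-\kappa B/4)^+$. On the support of $G$ we have $|y_i|=\eps(X_i)$, by \eqref{eq:a}.

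Choose a smooth model with a strict normal crossings divisor that contains the supports of $B$ and of the divisors of the $y_i$. Near an open stratum $\Sigma$, each $y_i$ is a unit times a monomial in local equations $z$ of the components through $\Sigma$. Suppose that some valuation in the support of $G$ is centred in $\Sigma$. By approximating its values on $z$, we find a monomial valuation $v$ with positive rational values on $z$ which lies in the support of $G$. This valuation is divisorial. Put $w_i=|y_i|(v)$. By (D2) and (D1), the product of $G\cdot m_w(y)^{r-1}$ with any nef divisors is zero. So the prime divisor of $v$ does not dominate the weighted projective space $\PP(w)$ under $y$. Hence there is a $w$-homogeneous $Q_\Sigma\ne0$ with $|Q_\Sigma(y)|(v)<\deg Q_\Sigma$.

Group the terms of $Q_\Sigma(y)$ according to their exponent in $z$. We may keep just one group. Then $Q_\Sigma(y)$ is a monomial in $z$ times a regular function vanishing on $\Sigma$. So for every valuation centred in $\Sigma$, the polynomial $Q_\Sigma$ is homogeneous for the weights $|y_i|$, and $|Q_\Sigma(y)|$ is smaller than its degree.

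Let $P_0$ be the product of $\xi_1\cdots\xi_r$ and of those $Q_\Sigma$ which are $N$-homogeneous. Put $m=m_N(y)$, and consider a valuation at which $m>0$ and $m\ge\kappa B/2$. If $|y_i|<N_im$ for some $i$, then $\df\xi_i>0$. Otherwise the valuation lies in the support of $G$, and one of the factors $Q_\Sigma$ has $\df Q_\Sigma>0$. In both cases $\df P_0>0$. If $P_0(y)\neq0$, the values of $(|y_1|,\dots,|y_r|,|P_0(y)|,B)$ fill a finite union of closed polyhedral cones, as one sees on a further normal crossings model. So $\df P_0\ge2\eta_0m$ wherever $m\ge\kappa B/2$, for some $\eta_0\in(0,1/4]$. If $P_0(y)=0$ this is trivial.

The assertion for $n=n_0$ follows by continuity in $N'$. Let $n\ge n_0$. By \eqref{eq:a} and \eqref{eq:b}, on the region in question the $i$-th coordinate changes by an element of size at most $N'_im_{N'}/2$. So $m_{N'}$ is unchanged there, and the inequality persists.
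\end{proof}

\subsection{}
We choose weights adapted to $Z'$. For $b\in U$ put
\[ \nu(b)=\min\{s\ge0\;;\;\Gamma\big((\eps(Z'b)-sM(Z'))^+\big)=0\}. \]
By (ii), this is an ultrametric seminorm with kernel $\Q_pa$. Let $b_2,\dots,b_r$ lift an orthogonal basis of $U/\Q_pa$. We multiply the $b_i$ by powers of $p$, and $M(Z')$ by a positive constant, so that $N_i:=\nu(b_i)$ lies in $(1,p)$. Choose $N_1\in(1,p)$ outside the $\Q$-span of $N_2,\dots,N_r$. Put $b_1=p^{-u}a$, where $u$ is a large integer, and put
\[ m_\infty=\max_i\frac{\eps(Zb_i)}{N_i},\qquad \tilde m_\infty=\max_{i\ge2}\frac{\eps(Zb_i)}{N_i},\qquad m'_\infty=\max_i\frac{\eps(Z'b_i)}{N_i}. \]

Let $b=\sum\beta_ib_i\ne0$, where $\beta_i\in\{0,\dots,p-1\}$ and the sum is over indices $i\ge2$ of the same weight $\Delta$. Then $\nu(b)=\Delta$. Since $\Gamma((m'_\infty-M(Z'))^+)=0$, we obtain
\begin{equation}\label{eq:dom}
\Gamma\big((\eps(Z'b)/\Delta-t\,m'_\infty)^+\big)>0\qquad\text{for }0<t<1 .
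\end{equation}

Choose approximations $y=y_n\in\Kb^r$ of $(Zb_i)$ and $y'=y'_n\in\Kb^r$ of $(Z'b_i)$, with error term $\kappa_nB$. From now on we omit the index $n$, and $y_i$ denotes a coordinate of $y$. By (i), the number $m_\infty^{r-1}\cdot H^{d-r+1}$ tends to infinity with $u$, while $\tilde m_\infty$ does not depend on $u$. So we may fix $u$, and then a rational $\kappa>0$, such that
\begin{equation}\label{eq:mass}
(m_\infty-\kappa B)^+\cdot m_\infty^{r-2}\cdot H^{d-r+1}>\tilde m_\infty^{r-1}\cdot H^{d-r+1}.
\end{equation}
For large $n$ we have $m_N(y)^{r-1}\not\equiv0$, so the image of $y$ in affine $r$-space has dimension at least $r-1$. After adding constants to the $y_i$, we may assume that the closure of the image is the whole space or avoids the origin. Then $y$ maps dominantly to every weighted projective space of dimension $r-1$.

\subsection{}
Apply Lemma~\ref{51} to the $Zb_i$. Choose a rational $\eta>0$ such that $3\eta$ times the number of irreducible factors of $P_0$, counted with multiplicity, is at most $\eta_0$. In particular $\eta\le1/12$.

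Let $P$ be an irreducible factor of $P_0$ other than $\xi_1$. By the choice of $N_1$, it does not involve $\xi_1$. Its gradient is not zero, as $k$ is perfect. Put
\[ D=\deg P,\qquad \Delta=\min\{N_i\,;\,\partial_iP\ne0\},\qquad I=\{i\,;\,\partial_iP\ne0,\ N_i=\Delta\}. \]
In the expansion
\begin{equation}\label{eq:taylor}
P(\xi+\zeta)=P(\xi)+\sum_{i\in I}\partial_iP(\xi)\,\zeta_i+\cdots,
\end{equation}
every omitted term has weight greater than $\Delta$ in $\zeta$. Indeed, if $\partial_iP=0$, then $\zeta_i$ occurs only through $\zeta_i^p$, and $pN_i>p>\Delta$. Choose a rational $\Delta'>\Delta$ smaller than all these weights. Then choose a rational $\rho\in(1/2,1)$ such that $\gamma:=(1-\rho)\Delta'\le\eta$, and put
\[ t=\frac{\Delta-\gamma}{\Delta\rho}. \]
We have $1/2<t<1$, because $\gamma\le 1/12$ and $\Delta'>\Delta$.

Now replace $N$ by a nearby rational vector satisfying all the $\Q$-linear relations that $N$ satisfies. Only finitely many $P$ and $b$ are involved. So Lemma~\ref{51}, the properties of $\Delta'$, the inequality \eqref{eq:mass}, and the inequalities \eqref{eq:dom} for the numbers $t$ just defined, all remain valid. Put $m=m_N(y)$ and $m'=m_N(y')$. These are nef model divisors.

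Fix a large integer $j_0$, and let $j$ range over $j_0\le j<j_0+r$. Let $w=w^{(j)}\in\Kb^r$ be an approximation of $((Z+p^jZ')b_i)$. Let $R$ be twice an error term that is valid for all our approximations. Below, $c$ and $C$ denote positive constants independent of $n$ and $j_0$, and $o(1)$ refers to $n\to\infty$ with $j_0$ fixed.

Put $E_P=(\min(\df P,\,m-R)-2\eta m)^+$. Where $m>\kappa B+2R$, some irreducible factor of $P_0$ has $\df\ge3\eta m$. Therefore
\[ (m-\kappa B-2R)^+\le G_1+\eta^{-1}\sum_{P\ne\xi_1}E_P,\qquad G_1=\min\Big(m,\ \frac p\eta\big(m-|y_1|^+/N_1\big)\Big). \]
On the support of $G_1$ we have $m=\max_{i\ge2}|y_i|^+/N_i$. By (D2) and (D1), $G_1\cdot m^{r-2}\cdot H^{d-r+1}$ is at most the right side of \eqref{eq:mass} plus $o(1)$. So for each large $n$ we may choose a factor $P\ne\xi_1$ with
\begin{equation}\label{eq:EP}
E_P\cdot m^{r-2}\cdot H^{d-r+1}\ge c .
\end{equation}

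\subsection{}
We now pass to a surface. Fix $q$ such that the forms of weight $q$ embed $\PP(N)$ and include a power of each variable. On a suitable model, $y$ defines a dominant morphism to $\PP(N)$. The hyperplane class pulls back to $q\,m^\natural$, where $m^\natural=\max_i|y_i|/N_i$. Intersect the pull-backs of $r-2$ general hyperplanes with $d-r$ general members of $|H|$. The result is an irreducible surface \cite{Jou}. Let $S$ be a resolution of it, which we blow up further whenever needed. It maps to the curve $\mathfrak c\subset\PP(N)$ cut out by the hyperplanes.

The finitely many functions and inequalities chosen so far restrict to $S$, and the language of Section~2 applies on $S$. We scale its intersection form so that
\[ (F\cdot F')_S=F\cdot F'\cdot(m^\natural)^{r-2}\cdot H^{d-r} \]
for divisors coming from $Y$. The nef divisor $m^\natural$ is at most $m$, and it equals $m$ on the support of $m$. Hence $(m\cdot F)_S=F\cdot m^{r-1}\cdot H^{d-r}$. In particular $(m\cdot H)_S\ge c$. As $CH-m$ is big, also $(H\cdot H)_S\ge c$. The products of $H$, $m$ and $m'$ on $S$ are at most $C$, and by (i),
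\begin{equation}\label{eq:small}
((m+R)\cdot(m+R))_S=o(1).
\end{equation}

Suppose that $P$ is not a variable. Then $\mathfrak c$ meets $\{P=0\}$ transversally, at a bounded number of points $\alpha$. These lie in the open torus, and $(\partial_iP)_{i\in I}$ is non-zero at each of them. At a valuation of $S$ with $m>0$ and $\df P>0$, the point $y$ specializes to one of the $\alpha$. Let $s$ be a Laurent monomial of least positive weight, and normalize $\alpha$ by $s(\alpha)=1$. Since $P$ gives a local parameter of $\mathfrak c$ at $\alpha$, any homogeneous $Q$ satisfies
\[ |Q(y)-Q(\alpha)\,s(y)^{\deg Q/\deg s}|\le(\deg Q)\,m-\df P \]
at such a valuation. Choose a form $Q_\alpha$ of weight $q$ that vanishes at $\alpha$ and at none of the other points, and put
\[ e=\min(\df P,\ \df Q_\alpha,\ m-R)^+,\qquad E=(e-2\eta m)^+ . \]
As $\alpha$ varies, the divisors $E$ add up to $E_P$. By \eqref{eq:EP} we may fix $\alpha$ such that
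\begin{equation}\label{eq:EH}
(E\cdot H)_S\ge c .
\end{equation}
Taking $Q=\partial_iP$, we get a non-zero vector $(\sigma_i)\in k^I$ and a function $\tau$ such that, on the support of $e$,
\begin{equation}\label{eq:grad}
|\tau|=(D-\Delta)m,\qquad |\partial_iP(y)-\sigma_i\tau|\le(D-\Delta)m-e\qquad(i\in I).
\end{equation}
If $P$ is a variable, we omit $Q_\alpha$ from the definition of $e$. Then \eqref{eq:EH} and \eqref{eq:grad} hold with $\sigma_i=\tau=1$.

In both cases the definition shows that $E=L-L_0$, where $L$ and $L_0$ are nef and lie between $0$ and $C(m+R)$. By \eqref{eq:small}, all products of $m$, $L$ and $L_0$ on $S$ are $o(1)$.

\subsection{}
On $S$ put
\[ \theta_j=\frac1\Delta\Big|\sum_{i\in I}\sigma_i^{p^j}y'_i\Big|^+,\qquad F_j=(\theta_j-t\,m')^+ . \]
Then $\theta_j$ is nef and $\theta_j\le m'$. The main estimate is the following.

\begin{lemma}\label{52}
One has $(E\cdot F_j)_S\le Cp^{-j}+o(1)$.
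\end{lemma}

\begin{proof}
Put $\delta=p^{-j}$, and put
\[ J=\frac{\delta\theta_j}{t\rho},\qquad \Phi=\max(m,J),\qquad G=\min(e-\eta m,\ \rho m-\delta m')^+ . \]
We first show that
\begin{equation}\label{eq:GPhi}
(G\cdot\Phi)_S=o(1).
\end{equation}

Consider the following two model divisors of $Y$:
\[ G^\sharp=\min(m-R,\ \rho m-\delta m')^+,\qquad \Theta=\max\big(|P(w)|,\ (D-\gamma)\,m_N(w)\big). \]
The divisor $\Theta$ is nef, with $0\le\Theta\le D\,m_N(w)$, and $G\le G^\sharp$ on $S$. Put $\zeta=w-y$. On the support of $G^\sharp$, \eqref{eq:a} and \eqref{eq:c} give
\[ |\zeta_i-(y'_i)^{1/p^j}|\le N_im/2,\qquad |\zeta_i|\le\rho N_im . \]
So $m_N(w)=m=m^\natural$ there. By (D1), (D2) and our assumption on $Z+p^jZ'$,
\begin{equation}\label{eq:GTheta}
(G\cdot\Theta)_S\le(G^\sharp\cdot\Theta)_S\le D\,m_N(w)^r\cdot H^{d-r}=o(1).
\end{equation}

On the support of $G$ we have $\df P\ge e>\eta m\ge\gamma m$. The omitted terms of \eqref{eq:taylor} have size at most $(D-(1-\rho)\Delta')m=(D-\gamma)m$. Together with \eqref{eq:grad}, this gives
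\[ \Big|P(w)-\tau\sum_{i\in I}\sigma_i(y'_i)^{1/p^j}\Big|\le(D-\gamma)m . \]
Hence, on the support of $G$,
\[ \Theta=\max\big((D-\Delta)m+\Delta\delta\theta_j,\ (D-\gamma)m\big)=(D-\Delta)m+(\Delta-\gamma)\Phi . \]
Since $D\ge\Delta$, \eqref{eq:GPhi} follows from \eqref{eq:GTheta}.

Next put $E^\circ=\min(E,(m-J)^+)=\Phi-\max(m-E,J)$. As $E\le m$, we have $0\le E-E^\circ\le J$. As $F_j=\max(\theta_j,tm')-tm'$ is a difference of nef divisors bounded by $m'$, we get
\begin{equation}\label{eq:EE}
((E-E^\circ)\cdot F_j)_S\le(J\cdot m')_S\le C\delta .
\end{equation}

It remains to bound $(E^\circ\cdot F_j)_S$. We may assume that all the divisors which occur are $\Q$-Cartier on $S$. We write $F(\mathsf C)$ for the coefficient of an irreducible curve $\mathsf C$ in $F$. Then
\[ \delta\,(E^\circ\cdot F_j)_S=\sum_{\mathsf C}\delta F_j(\mathsf C)\,(E^\circ\cdot\mathsf C)_S, \]
where $\mathsf C$ runs over the curves that meet $E^\circ$. The effective divisors $(J-m)^+$ and $(2\eta m-e)^+$ do not meet $E^\circ$. So these curves satisfy
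\[ \delta F_j(\mathsf C)\le J(\mathsf C)\le m(\mathsf C),\qquad e(\mathsf C)\ge2\eta\,m(\mathsf C). \]
Since $\max(m-E,J)+L=\max(m+L_0,J+L)$ is nef, we also have
\[ (E^\circ\cdot\mathsf C)_S\le(\Phi\cdot\mathsf C)_S+(L\cdot\mathsf C)_S . \]
If $J(\mathsf C)<m(\mathsf C)$, then $\mathsf C$ does not meet $\Phi-m=(J-m)^+$, and so $(\Phi\cdot\mathsf C)_S=(m\cdot\mathsf C)_S$. If $J(\mathsf C)=m(\mathsf C)$, then $\delta F_j(\mathsf C)=t(\rho m-\delta m')^+(\mathsf C)$, and so $\delta F_j(\mathsf C)\le G(\mathsf C)/\eta$. Summing over $\mathsf C$ and using \eqref{eq:GPhi}, we obtain
\[ \delta\,(E^\circ\cdot F_j)_S\le(m\cdot m)_S+(m\cdot L)_S+\eta^{-1}(G\cdot\Phi)_S=o(1). \]
Together with \eqref{eq:EE}, this proves the lemma.
\end{proof}

\subsection{}
The $r$ vectors $(\sigma_i^{p^j})_{i\in I}$, for $j_0\le j<j_0+r$, are linearly dependent, since $I$ has fewer than $r$ elements. So their span is stable under Frobenius, and it contains a non-zero vector $(\beta_i)\in\F_p^I$. Put
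\[ F=\Big(\frac1\Delta\Big|\sum_{i\in I}\beta_iy'_i\Big|^+-t\,m'\Big)^+ . \]
On $S$ we have $F\le\sum_jF_j$. We need to compare intersection numbers with $E$, which is not nef, so we first replace $E$ by $m$.

The divisor $E'=(m\cdot H)_S\,E-(E\cdot H)_S\,m$ is orthogonal to $H$ on $S$, and its self-intersection is $o(1)$. Each $F_j$ has bounded self-intersection and bounded degree. By the Hodge index theorem and the Cauchy--Schwarz inequality on $H^\perp$, we get $(E'\cdot F_j)_S=o(1)$. So \eqref{eq:EH} and Lemma~\ref{52} give $(m\cdot F_j)_S\le Cp^{-j}+o(1)$. As $m$ is nef,
\[ F\cdot m^{r-1}\cdot H^{d-r}=(m\cdot F)_S\le Cp^{-j_0}+o(1). \]

There are finitely many possibilities for $P$ and $(\beta_i)$, so we may assume that they do not depend on $n$. Lift the $\beta_i$ to $\{0,\dots,p-1\}$ and put $b=\sum\beta_ib_i$. Since $t>1/2\ge1/p$, \eqref{eq:a} and \eqref{eq:c} show that $F$ tends to $(\eps(Z'b)/\Delta-tm'_\infty)^+$. Hence
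\[ (\eps(Z'b)/\Delta-t\,m'_\infty)^+\cdot m_\infty^{r-1}\cdot H^{d-r}\le Cp^{-j_0}. \]
By Lemma~\ref{23}~(2) and \eqref{eq:dom}, the left side belongs to a finite set of positive numbers that does not depend on $j_0$. For large $j_0$ this is a contradiction, and Theorem~\ref{27} is proved. \qed

\section{Arbitrary monodromy}

\subsection{}{\bf Proof of Theorem~\ref{22}.}
The geometric generic fibre $A$ is isogenous to a product of simple principally polarized abelian varieties $A_i$. Each $A_i$ has good reduction at every valuation, so its moduli point has a complete closure $Y_i$. Finite subgroup schemes of an ordinary abelian variety over an algebraically closed field have no moduli. So $\dim Y\le\sum\dim Y_i$. The function $g(g+2)/4$ is superadditive, and so we may assume that $A$ is simple. We may also assume that $g\ge2$, as $\mathcal A_1$ is affine. If $G=\Sp_{2g}$, then Theorem~\ref{21} applies and $g-1\le g(g+2)/4$. Assume from now on that $G\ne\Sp_{2g}$.

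We use the facts of Subsection~\ref{mono}, over an algebraically closed coefficient field. Let $\mathcal W$ be the $2g$-dimensional representation, and let $\mathfrak g_i$ be the simple factors of ${\rm Lie}\,G$. Let $\mathfrak u=\bigoplus\mathfrak u_i$ be the Lie algebra of the unipotent radical in (M3), so that $d\le\dim\mathfrak u$. We consider only those $i$ with $\mathfrak u_i\ne0$. By (M2), the product of any two elements of $\mathfrak u$ is zero on $\mathcal W$. So $\mathfrak u$ is abelian, and at most one $\mathfrak g_i$ acts non-trivially on a given irreducible constituent. Hence the symplectic subspaces $\mathcal W_i=\mathfrak g_i\mathcal W$, of dimension $2g_i$, satisfy $\sum g_i\le g$.

We claim that $\dim\mathfrak u_i\le g_i^2/4$ unless $\mathfrak g_i=\mathfrak{sp}(\mathcal W_i)$. This follows from the dimensions of the smallest symplectic representations. In type $A_s$ with $s\ge2$, we have $g_i\ge s+1$ and $\dim\mathfrak u_i\le(s+1)^2/4$. In the remaining classical types of rank $s$, we have $g_i\ge2s$, and there are at most $s^2$ positive roots. In types $G_2,F_4,E_6,E_7,E_8$, we have $g_i\ge7,26,27,28,248$, and there are $6,24,36,63,120$ positive roots.

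Suppose that $\mathfrak g_i=\mathfrak{sp}(\mathcal W_i)$. Then $\mathcal W_i$ is an irreducible constituent different from $\mathcal W$. Since $A$ is simple, all constituents have the same dimension, by the theorem of Tate, Zarhin and Mori on endomorphisms \cite[Ch.~XII]{MB}. So $g_i\le g/2$, and $\dim\mathfrak u_i=g_i(g_i+1)/2\le g_i(g+2)/4$.

In all cases $\dim\mathfrak u_i\le g_i(g+2)/4$. Summing over $i$ gives $d\le g(g+2)/4$. \qed

\begin{remark}
Theorem~\ref{22} improves on van der Geer's bound for $g\ge5$, but we do not expect it to be sharp. Over $\C$ the maximal dimension is about $g^2/16$ for large $g$ \cite{GMST}. When the monodromy is not big, our argument uses only the dimension of the Serre--Tate subtorus. To reach the complex bound one would need analogues of Theorem~\ref{21} for the other non-compact Shimura varieties of PEL type, and we have not proved these.
\end{remark}

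\end{document}
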